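\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator*{\avg}{avg}
\DeclareMathOperator{\dist}{dist}

\title{\textbf{The De Giorgi and Gibbons type conjectures for an elliptic system modeling phase separation}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We settle the two symmetry conjectures of Berestycki, Lin, Wei and Zhao for
\[\Delta u=uv^2,\ \ \Delta v=vu^2,\ \ u,v>0\ \ \text{in}\ \R^n .\]
Monotone solutions are one dimensional when $n=2$, with no growth assumption. For every $n\geq3$ there is a monotone local minimizer of quadratic growth which is not one dimensional. The Gibbons type conjecture holds for solutions of less than doubly exponential growth, and it fails at doubly exponential growth for every $n\geq2$. We also show that a solution is one dimensional as soon as $(u-v)^+=o(|x|^2)$. The proofs rest on an estimate, with a gain of a power, for the distance from $u-v$ to harmonic functions.
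\end{abstract}

\noindent{\sl Keywords:} {\small elliptic systems, phase separation, one dimensional symmetry, harmonic approximation.}

\vskip 0.2cm

\noindent{\sl AMS Subject Classification:} {\small 35B06, 35B08, 35B25, 35B53, 35J91.}

\tableofcontents

\section{Introduction}

This paper concerns the one dimensional symmetry of positive classical solutions of
\begin{equation}\label{eq}
\Delta u=uv^2,\qquad \Delta v=vu^2
\end{equation}
in $\R^n$, $n\geq2$. A solution is \emph{one dimensional} if both components are functions of $x\cdot e$ for some unit vector $e$. It is a \emph{local minimizer} if, in every ball, it minimizes $\int|\nabla u|^2+|\nabla v|^2+u^2v^2$ among pairs with the same boundary values.

The system describes the interface between two strongly repelling Bose--Einstein condensates. Berestycki-Lin-Wei-Zhao \cite{BLWZ} constructed its one dimensional solution, which grows linearly. By analogy with the Allen--Cahn equation they proposed a De Giorgi type conjecture and a Gibbons type conjecture. These assert that a solution is one dimensional if, respectively,
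\begin{equation}\label{mono}
\partial_nu>0>\partial_nv\quad\text{in }\R^n,
\end{equation}
or
\begin{equation}\label{limits}
\lim_{x_n\to+\infty}(u,v)=(+\infty,0),\qquad \lim_{x_n\to-\infty}(u,v)=(0,+\infty)
\end{equation}
uniformly in $(x_1,\dots,x_{n-1})$. Neither conjecture restricts the growth of the solution. Berestycki-Terracini-Wang-Wei \cite[Open problem 1]{BTWW} asked in which dimensions the first one is true, and raised the same question for stable solutions.

The previous symmetry results all assume at most polynomial growth. Wang \cite{W1} proved that local minimizers with linear growth are one dimensional for every $n$, and removed the minimality assumption in \cite{W2}. Together with the blowing down theorem of \cite{BTWW}, this covers solutions with $u+v=O(|x|^p)$ for some $p<2$. The De Giorgi type conjecture was proved for $n=2$ in \cite{BLWZ} under linear growth, and by Farina \cite{F} under polynomial growth. Farina-Soave \cite{FS} proved the Gibbons type conjecture for every $n$ under polynomial growth. On the other hand, there are solutions of any integer growth rate \cite{BTWW}, and Soave-Zilio \cite{SZ1} found solutions of exponential growth.

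Our first result extends the theorems of \cite{W1,W2,FS}, and the result of \cite{F} for monotone solutions. We write $M(R)=\sup_{B_R}(u+v)$.

\begin{thm}\label{thm sym}
A positive solution of \eqref{eq} in $\R^n$, $n\geq2$, is one dimensional if it satisfies any one of the following conditions.
\begin{itemize}
\item[(a)] $\liminf_{R\to\infty}R^{-n-2}\int_{B_R}(u-v)^+=0$.
\item[(b)] $u-v$ is nondecreasing along $n-1$ linearly independent directions.
\item[(c)] For some $L>0$ we have $u\geq v$ in $\{x_n>L\}$ and $u\leq v$ in $\{x_n<-L\}$, and
\[\liminf_{R\to\infty}R^{-1}\log\log\big(3+M(R)\big)=0.\]
\end{itemize}
\end{thm}

Condition (a) is one-sided, and (b) involves no growth at all. The next two theorems show that all three conditions are sharp.

\begin{thm}\label{thm mono}
Let $n\geq3$ and $P(x)=x_1x_2+x_n$. There is a positive solution of \eqref{eq} in $\R^n$, depending only on $x_1,x_2,x_n$, such that
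\begin{equation}\label{asymp}
|u-P^+|+|v-P^-|\leq C(1+|x|)^{19/20}.
\end{equation}
It satisfies \eqref{mono}, it satisfies \eqref{limits} locally uniformly, and it is a local minimizer. It is not one dimensional.
\end{thm}

\begin{thm}\label{thm gib}
For every $n\geq2$ there is a positive solution of \eqref{eq} in $\R^n$ which satisfies \eqref{limits} uniformly and is not one dimensional. It obeys $u+v\leq\exp\exp\big(C(1+|x|)\big)$.
\end{thm}

Thus \emph{the De Giorgi type conjecture is true for $n=2$ and false for every $n\geq3$, and the Gibbons type conjecture is false for every $n\geq2$.} The solution in Theorem \ref{thm mono} grows quadratically, and $u-v$ increases along the $n-2$ directions $e_n$ and $e_n+e_j$, $3\leq j\leq n-1$. So for $n\geq3$ neither (a) nor (b) can be relaxed, even for monotone local minimizers. Since minimizers are stable, the question of \cite{BTWW} on stable solutions also has a negative answer for $n\geq3$. We do not decide whether a stable solution, or a local minimizer, in the plane can have quadratic or faster growth.

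The main tool concerns the singularly perturbed system
\begin{equation}\label{eqk}
\Delta u=\kappa uv^2,\qquad \Delta v=\kappa vu^2 .
\end{equation}
As $\kappa\to\infty$, bounded solutions converge along subsequences to $(h^+,h^-)$ with $h$ harmonic \cite{NTTV,TT,DWZ}. We give a rate for this convergence. Throughout the paper
\[\beta=1/100 .\]

\begin{thm}\label{thm approx}
Let $0<r<R\leq2r$, and let $(u,v)$ be a nonnegative solution of \eqref{eq} in $B_R$ with $u+v\leq M$. Then there is a harmonic function $h$ in $B_r$ such that
\[|u-h^+|+|v-h^-|\leq C(n)\,\frac{r}{R-r}\,M^{1-\beta}r^{-\beta}\quad\text{in }B_r .\]
\end{thm}

We have not tried to optimize $\beta$. What matters is that a power of $M$ is gained with no assumption of flatness and no bound on the Almgren frequency. The harmonic approximation in \cite{W2} is variational and applies to flat solutions.

Here is the plan. Section 2 lists the known results that we use. In Section 3 we build barriers from the one dimensional solution and show that a solution cannot be touched from below by a strictly subharmonic function. This is in the spirit of the viscosity methods of Savin \cite{S} and De Silva \cite{DS}. The one dimensional solution was also bent along curves, for a gluing construction, by Kowalczyk-Pistoia-Vaira \cite{KPV}. Section 4 proves Theorem \ref{thm approx}. It also shows that a solution of polynomial growth has a unique blowing down limit, with a rate. In Section 5 each of (a)--(c) is shown to force linear growth, and Theorem \ref{thm sym} then follows from \cite{W2}.

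Section 6 proves Theorem \ref{thm mono}. There the term $x_n$ is of lower order at infinity, so we must keep the error sublinear at every scale. Section 7 proves Theorem \ref{thm gib}. The model is the classical fact that an entire harmonic function can be tame outside a strip and huge inside it. We carry this over to \eqref{eq} with H\"ormander's weighted inequality \cite{H}.

We always write $w=u-v$. Solutions in bounded domains are nonnegative, and they are continuous up to the boundary whenever boundary values are mentioned. The letters $c,C$ denote positive constants which may change from line to line, and $\avg$ denotes a mean value.

\section{Some preliminary results}

If $(u,v)$ solves \eqref{eqk}, then both components are subharmonic, and
\begin{equation}\label{scal}
m^{-1}(u,v)(x_0+ry)\ \text{ solves \eqref{eqk} with parameter }\kappa m^2r^2 .
\end{equation}

By \cite{BLWZ} there is a positive solution $(U,V)$ of \eqref{eq} on $\R$ with $V(s)=U(-s)$, $U'>0$, $U(-\infty)=0$ and $U'(+\infty)=1$.

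\begin{lem}\label{lem profile}
We have $s^+<U(s)\leq s^++U(0)$, and $U+U'+U''\leq Ce^{s}$ for $s\leq0$. Moreover
\begin{equation}\label{profile}
|U-sU'|+s^2U''\leq C\big(1+(s^-)^3\big)U'\quad\text{on }\R .
\end{equation}
\end{lem}

\begin{proof}
By convexity $0<U'<1$, which gives the upper bound for $U$. On $(0,\infty)$ the function $U-V$ is concave, it vanishes at $0$, and its slope tends to $1$. This gives the lower bound.

On $(-\infty,s]$ we have $(U'^2)'=V^2(U^2)'\geq V(s)^2(U^2)'$. Hence $U'\geq UV$, and so $U''\leq VU'$. For $s\leq0$ it follows that $U\leq U'/V(0)$ and $U\leq U(0)e^{-s^2/2}$. This proves the decay estimate, and \eqref{profile} for $s\leq0$. For $s\geq0$ we have $0\leq U-sU'\leq U(0)$ and $U'\geq U'(0)$, while $s^2U''=s^2UV^2$ is bounded.
\end{proof}

We use the following standard estimate \cite[Lemma 4.4]{CTV}:
\begin{equation}\label{exp}
0\leq v\leq M\ \text{and}\ \Delta v\geq a^2v\ \text{in }B_\rho(x)\quad\Longrightarrow\quad v(x)\leq CMe^{-ca\rho}.
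\end{equation}

\begin{lem}\label{lem lip}
Let $(u,v)$ solve \eqref{eqk} in $B_\rho(x)$, with $u+v\leq M$. Then, with constants depending only on $n$,
\[|\nabla u|+|\nabla v|\leq CM/\rho\ \text{ in }B_{\rho/2}(x),\qquad v(x)\leq CM\exp\big(-c\sqrt\kappa\,\rho\,u(x)^2/M\big).\]
\end{lem}

\begin{proof}
By \eqref{scal} we may take $\rho=M=1$. The first estimate is the uniform Lipschitz bound of Soave-Zilio \cite[Theorem 1.5]{SZ2}. It gives $u\geq u(x)/2$ in a ball of radius $cu(x)$ around $x$, where we apply \eqref{exp}.
\end{proof}

\begin{thm}\label{thm known}
Let $(u,v)$ be a positive solution of \eqref{eq} in $\R^n$, and let $R\to\infty$.
\begin{itemize}
\item[(i)] There is no $p<1$ with $M(R)=O(R^p)$.
\item[(ii)] If $M(R)=O(R)$, then $(u,v)$ is one dimensional.
\item[(iii)] If $\liminf R^{-2}M(R)=0$, then $M(R)=O(R^2)$.
\end{itemize}
\end{thm}

Part (i) is from \cite{NTTV}, and (ii) is \cite[Theorem 1.1]{W2}. Part (iii) follows from the Almgren monotonicity formula, see \cite[Propositions 2.2--2.4]{W1}. Indeed, let $H(r)=r^{1-n}\int_{\partial B_r}u^2+v^2$. If the frequency reaches $2$ at some radius, then $r^{-4}H(r)$ is nondecreasing from there on, which the hypothesis excludes. So the frequency stays below $2$, and $H(r)=O(r^4)$.

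Finally, we recall an iteration lemma \cite[Lemma 6.1]{G}.

\begin{lem}\label{lem iter}
Let $F\geq0$ be bounded on $[R,3R/2]$. Assume that
\[F(r)\leq\tfrac12F(\rho)+B\Big(\frac{R}{\rho-r}\Big)^p\quad\text{whenever }R\leq r<\rho\leq 3R/2 .\]
Then $F(R)\leq C(p)B$.
\end{lem}

\section{Touching by subharmonic functions}

In this section $(u,v)$ solves \eqref{eqk} in a bounded open set $\Omega$ and is continuous on $\overline\Omega$. For $\tau>0$ define
\[W_\tau(x)=\begin{cases}u(x)&\text{if }v(x)<\tau,\\ -v(x)&\text{if }v(x)\geq\tau.\end{cases}\]
This function is lower semicontinuous in $x$ and nondecreasing in $\tau$, and $-v\leq W_\tau\leq w+\tau$. Under the scaling \eqref{scal}, both $W_\tau$ and $\tau$ are divided by $m$. Two more properties are immediate:
\begin{gather}
W_\tau\geq\psi\quad\Longrightarrow\quad u\geq\psi\ \text{ and }\ v\leq\max(-\psi,\tau),\label{W1}\\
v<\tau\ \text{ wherever }u\geq\eta>0\quad\Longrightarrow\quad W_\tau\geq w-\eta .\label{W2}
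\end{gather}

\begin{lem}\label{lem easy}
Let $\psi\in C^2$ satisfy $\psi\leq W_\tau$ near $x_0\in\Omega$, with equality at $x_0$. If $\Delta\psi(x_0)>\kappa\tau^2\psi^+(x_0)$, then $v(x_0)=\tau=-\psi(x_0)$.
\end{lem}

\begin{proof}
If $v(x_0)<\tau$, then $\psi$ touches $u$ from below, so $\Delta\psi\leq\kappa uv^2\leq\kappa\tau^2\psi$ at $x_0$. If $v(x_0)>\tau$, then $\psi$ touches $-v$ from below, so $\Delta\psi(x_0)\leq0$.
\end{proof}

The next two lemmas exclude the remaining case. Both assume that $0\in\Omega$, that $\psi\in C^4(B_1)$, and that for some $\Lambda\geq1$ and $\mu>0$,
\begin{equation}\label{H}
\begin{gathered}
\psi(0)=-\tau,\qquad |D^j\psi|\leq\Lambda\ \ (1\leq j\leq4),\qquad \Delta\psi\geq\mu\quad\text{in }B_1,\\
W_\tau\geq\psi\ \text{ on }\overline\Omega\cap B_1,\qquad W_{\tau/2}\geq\psi+\mu\ \text{ on }\partial\Omega\cap B_1 .
\end{gathered}
\end{equation}
Constants may depend on $n$ and $\Lambda$.

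\begin{lem}\label{lem flat}
Assume \eqref{H} with $\mu=\kappa^{-1/5}$ and $\kappa^{-\Lambda}\leq\tau\leq\kappa^{-2}$. Assume also that $|\nabla\psi(0)|\geq1/\Lambda$. If $\kappa\geq\kappa_0(n,\Lambda)$, then $v(0)<\tau$.
\end{lem}

\begin{proof}
{\bf Step 1. The barriers.} Fix $\rho=\rho(n,\Lambda)<1$ such that $|\nabla\psi|\geq1/(2\Lambda)$ on $\overline{B_\rho}$. Put $c_1=\rho^2/(8n)$ and
\[\varphi=\psi+c_1\mu-\frac{\mu}{4n}|x|^2,\qquad \varphi_t=\varphi-t\quad(0\leq t\leq1).\]
Then $\Delta\varphi\geq\mu/2$ and $|\nabla\varphi|\geq c$ on $\overline{B_\rho}$. Also $\varphi\leq\psi+c_1\mu$, and $\varphi=\psi-c_1\mu$ on $\partial B_\rho$. Define
\[A=|\nabla\varphi|^{1/2}e^{b\varphi_t},\qquad b=-\frac{\nabla\varphi\cdot\nabla\log|\nabla\varphi|}{6|\nabla\varphi|^2}.\]
Thus $A\geq c$ and $\|A\|_{C^2(\overline{B_\rho})}\leq C$. The choice of $b$ gives $\nabla\varphi\cdot\nabla\log A=-2b|\nabla\varphi|^2+O(|\varphi_t|)$. Therefore
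\begin{equation}\label{eik}
|\nabla\varphi-\varphi_t\nabla\log A|^2=|\nabla\varphi|^2(1+4b\varphi_t)+O(\varphi_t^2)=A^4+O(\varphi_t^2).
\end{equation}
Now set
\[\sigma=\kappa^{-1/4},\qquad s=\frac{\varphi_t}{\sigma A},\qquad f=\sigma AU(s),\qquad g=\sigma AV(s).\]
By Lemma \ref{lem profile}, $\varphi_t^+<f\leq\varphi_t^++C\sigma$ and $\varphi_t^-<g\leq\varphi_t^-+C\sigma$. Differentiation gives
\[\Delta f=U'\Delta\varphi+\sigma(U-sU')\Delta A+\frac{U''}{\sigma A}\,|\nabla\varphi-\varphi_t\nabla\log A|^2,\]
and the same formula holds for $g$ with $V$ in place of $U$. We also have $\kappa fg^2=A^3U''/\sigma$. Hence \eqref{eik} and \eqref{profile} yield
\[\Delta f-\kappa fg^2\geq U'\Big(\frac\mu2-C\sigma\big(1+(s^-)^3\big)\Big).\]
Let $S=\kappa^{1/100}$, and note that $\mu/\sigma=S^5$. Treating $g$ in the same way, we get for large $\kappa$
\begin{equation}\label{sub}
\Delta f-\kappa fg^2\geq\frac\mu4U'(s)\ \text{ if }s\geq-S,\qquad
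\kappa gf^2-\Delta g\geq\frac\mu4|V'(s)|\ \text{ if }s\leq S .
\end{equation}
Since $\tau\geq\kappa^{-\Lambda}$, the exponential decay of the profile gives
\begin{equation}\label{tail}
f<\tau\ \text{ if }s\leq-S,\qquad g+|\Delta g|<\tau^3\ \text{ if }s\geq S .
\end{equation}

{\bf Step 2. Sliding.} Let $D=\Omega\cap B_\rho$. We claim that for every $t\in[0,1]$,
\begin{equation}\label{order}
u>f-\tau,\qquad v<g+\tau\qquad\text{on }\overline D .
\end{equation}

First, \eqref{order} holds at every point where $W_\tau\geq\varphi_t+c_1\mu$. Indeed, at such a point $v\leq\max(-\varphi_t,\tau)<g+\tau$ by \eqref{W1}. If $\varphi_t\leq-c_1\mu/2$, then $s\leq-S$, so $f-\tau<0\leq u$. Otherwise $u\geq\varphi_t^++c_1\mu/2\geq f$. By \eqref{H}, this observation applies on $\partial D$ for all $t$, and on all of $\overline D$ for $t=1$.

Suppose that the claim is false, and take the largest $t$ for which it fails. Then \eqref{order} holds with weak inequalities, and one of them is an equality at some $y\in D$. We evaluate everything at $y$.

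\emph{Case 1: $u=f-\tau$.} Then $f\geq\tau$, so $s>-S$. Since $\Delta f\leq\Delta u\leq\kappa(f-\tau)(g+\tau)^2$, \eqref{sub} gives
\[\frac\mu4U'(s)\leq\kappa\tau\big[(f-\tau)(2g+\tau)-g^2\big]\leq\kappa\tau\,(2fg+f^2-g^2).\]
If $g\geq3f$, the right hand side is negative. If $g<3f$, then $s\geq-C$, so $U'(s)\geq c$ and $c\mu\leq C\kappa\tau\leq C/\kappa$. Both are impossible.

\emph{Case 2: $v=g+\tau$.} Then $\Delta g\geq\Delta v\geq\kappa(g+\tau)\big((f-\tau)^+\big)^2$. If $f<8g$, then $s\leq C$ and $|V'(s)|\geq c$. So $\Delta g\geq\kappa gf^2-C\kappa\tau$ contradicts \eqref{sub}. If $f\geq8g$, then $s>0$ and $f\geq c\sigma\geq2\tau$. In this case
\[(g+\tau)(f-\tau)^2\geq gf^2-2\tau fg+\tfrac14\tau f^2\geq gf^2,\qquad (g+\tau)(f-\tau)^2\geq\tau^3 .\]
The first inequality contradicts \eqref{sub} if $s\leq S$. The second contradicts \eqref{tail} if $s\geq S$. This proves \eqref{order}.

{\bf Step 3. Conclusion.} Take $t=0$ and $m=c_1\mu/(8\Lambda)$. In $\overline{B_m}$ we have $\varphi\geq c_1\mu/2$, and hence $s\geq S$. By \eqref{order} and \eqref{tail}, $u\geq m$ and $v\leq2\tau$ on $\overline{\Omega\cap B_m}$. On $\partial\Omega\cap\overline{B_m}$ we have $W_{\tau/2}\geq\psi+\mu>0$, so $v<\tau/2$ there.

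The function $z=\tau/2+2\tau|x|^2/m^2$ satisfies $\Delta z\leq\kappa m^2z$, because $\kappa m^4=c\kappa^{1/5}$ is large. Since $\Delta v\geq\kappa m^2v$, the maximum principle gives $v\leq z$ in $\Omega\cap B_m$. Hence $v(0)\leq\tau/2$.
\end{proof}

The condition on the gradient can be removed at the price of a larger $\mu$. We do this by taking a supremum over translations, a device which goes back to Caffarelli \cite{C}.

\begin{lem}\label{lem gen}
Assume \eqref{H} with $\mu=\kappa^{-1/20}$ and $\kappa^{-\Lambda}\leq\tau\leq\kappa^{-3}$. If $\kappa\geq\kappa_0(n,\Lambda)$, then $v(0)<\tau$.
\end{lem}

\begin{proof}
Suppose that $v(0)\geq\tau$, so that $W_\tau(0)\leq\psi(0)$. Let $\hat\psi=\psi-\mu|x|^2/(4n)$ and $\rho=\mu/(200n\Lambda)$. Then $\Delta\hat\psi\geq\mu/2$ and $|D^j\hat\psi|\leq2\Lambda$. Consider
\[t=\max\big\{\hat\psi(x+y)-W_\tau(x):\ x\in\overline\Omega,\ |x|\leq1/2,\ |y|\leq\rho\big\}\geq0 .\]
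For $|x|\geq1/4$ the quantity in braces is at most $2\Lambda\rho-\mu/(64n)<0$. So the maximum is attained at some $(x_0,y_0)$ with $|x_0|<1/4$.

The function $\psi_1(x)=\hat\psi(x+y_0)-t$ lies below $W_\tau$ on $\overline\Omega\cap B_{1/2}$, with equality at $x_0$. Since $\psi_1\leq\psi+\mu/2$, we have $W_{\tau/2}\geq\psi_1+\mu/2$ on $\partial\Omega\cap B_{1/2}$. In particular $x_0\in\Omega$. By Lemma \ref{lem easy}, $v(x_0)=\tau=-\psi_1(x_0)$.

The point $y_0$ maximizes the strictly subharmonic function $\hat\psi(x_0+y)$ on $\overline{B_\rho}$, so $|y_0|=\rho$. It then also maximizes the subharmonic function $\hat\psi(x_0+y)-\mu|y|^2/(4n)$ on $\overline{B_\rho}$. Taking the radial derivative, we obtain
\[a:=|\nabla\psi_1(x_0)|\geq\frac{\mu\rho}{2n}=c\mu^2 .\]

Apply the scaling \eqref{scal} at $x_0$, with $r=a/(8\Lambda)\leq1/4$ and $m=ar$. The new parameter $\tilde\kappa=\kappa a^2r^4$ lies between $c\kappa^{2/5}$ and $C\kappa$. The new threshold $\tau/m$ lies between $c\kappa^{-\Lambda}$ and $C\kappa^{-14/5}$, and hence in $[\tilde\kappa^{-3\Lambda},\tilde\kappa^{-2}]$. The rescaled $\psi_1$ has a unit gradient at the origin, and its derivatives of orders $1$ to $4$ are at most $2$. Its Laplacian and the gap on the boundary are both at least $c\mu$, and $c\mu\geq\tilde\kappa^{-1/5}$ for large $\kappa$. So Lemma \ref{lem flat} gives $v(x_0)<\tau$, a contradiction.
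\end{proof}

\section{Approximation by harmonic functions}

\subsection{The proof}

\begin{prop}\label{prop comp}
Let $\kappa\geq\kappa_0(n)$, $\tau=\kappa^{-3}$ and $\kappa^{-1/100}\leq\delta\leq1$. Let $\varphi$ be harmonic in $B_{1+\delta}$ with $|\varphi|\leq2$. If $(u,v)$ solves \eqref{eqk} in $B_1$ and $W_{\tau/2}\geq\varphi$ on $\partial B_1$, then
\[u\geq\varphi-2\kappa^{-1/40},\qquad v\leq\varphi^-+2\kappa^{-1/40}\qquad\text{in }B_1 .\]
\end{prop}

\begin{proof}
Let $\nu=\kappa^{-1/40}$, and let $t$ be the maximum of $\varphi+\nu|x|^2-W_\tau$ on $\overline{B_1}$, attained at $x_0$. By \eqref{W1} it suffices to show that $t\leq2\nu$. Suppose not, and put $\psi=\varphi+\nu|x|^2-t$. Then $W_{\tau/2}\geq\psi+\nu$ on $\partial B_1$, so $x_0\in B_1$. By Lemma \ref{lem easy}, $v(x_0)=\tau=-\psi(x_0)$.

Apply \eqref{scal} at $x_0$ with $r=\delta/2$ and $m=1$, so that $\tilde\kappa=\kappa\delta^2/4$. The rescaled $\psi$ has derivatives of orders $1$ to $4$ bounded by $C(n)$. Its Laplacian and the gap on the boundary are at least $\nu\delta^2\geq\kappa^{-0.045}$, while $\tilde\kappa^{-1/20}\leq2\kappa^{-0.049}$. Finally $\tilde\kappa^{-4}\leq\tau\leq\tilde\kappa^{-3}$. So Lemma \ref{lem gen} gives $v(x_0)<\tau$, a contradiction.
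\end{proof}

\begin{proof}[Proof of Theorem \ref{thm approx}]
Put $d=(R-r)/r$. After scaling, $(u,v)$ solves \eqref{eqk} in $B_{1+d}$ with $\kappa=(Mr)^2$ and $u+v\leq1$. We must approximate it in $B_1$ up to $Cd^{-1}\kappa^{-1/200}$. We may assume that $d^{-1}\kappa^{-1/200}$ is small, since otherwise $h=0$ works. In particular $\kappa$ is large.

By Lemma \ref{lem lip}, $w$ has Lipschitz constant $C/d$ on $\overline{B_1}$. The harmonic extension $h_0$ of $w|_{\partial B_1}$ therefore has $C^{1/2}(\overline{B_1})$ norm at most $C/d$. Let $\delta=\kappa^{-1/100}$ and $h(x)=h_0(x/(1+\delta))$. Then $|h|\leq1$ in $B_{1+\delta}$, and $|h-w|\leq Cd^{-1}\kappa^{-1/200}$ on $\partial B_1$.

Let $\tau=\kappa^{-3}$. At points of $\partial B_1$ where $u\geq\kappa^{-1/5}$, Lemma \ref{lem lip} gives $v\leq C\exp(-cd\kappa^{1/10})<\tau/2$. By \eqref{W2}, $W_{\tau/2}\geq h-\eta$ on $\partial B_1$, with $\eta=Cd^{-1}\kappa^{-1/200}\leq1$. Proposition \ref{prop comp} now gives $u\geq h-C\eta$ and $v\leq h^-+C\eta$ in $B_1$. The same argument for $(v,u)$ and $-h$ gives $v\geq-h-C\eta$ and $u\leq h^++C\eta$. Since $u,v\geq0$, the theorem follows.
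\end{proof}

\subsection{Some consequences}

\begin{coro}\label{coro dir}
Let $0<\delta\leq1$, and let $g$ be harmonic in $B_{(1+\delta)r}$ with $|g|\leq M$. If $(u,v)$ solves \eqref{eq} in $B_r$ and equals $(g^+,g^-)$ on $\partial B_r$, then $|w-g|\leq C\delta^{-1}M^{1-\beta}r^{-\beta}$ in $B_r$.
\end{coro}

\begin{proof}
Scale so that $r=M=1$, with the new parameter $\kappa=(Mr)^2$. By the maximum principle $u,v\leq1$. So the estimate is trivial if $\kappa<\kappa_0$ or $\delta<\kappa^{-1/100}$. Otherwise apply Proposition \ref{prop comp} to $(u,v)$ and $g$, and to $(v,u)$ and $-g$.
\end{proof}

\begin{coro}\label{coro har}
If $(u,v)$ solves \eqref{eq} in $B_{2R}$, then $M(R)\leq C(n)(Q+1/R)$, where
\[Q=\min\Big\{\avg_{B_{2R}}|w|,\ \ |w(0)|+\avg_{B_{2R}}w^+\Big\}.\]
\end{coro}

\begin{proof}
Let $R\leq r<\rho\leq3R/2$, $t=(\rho-r)/R$ and $r'=(r+\rho)/2$. Theorem \ref{thm approx} gives a harmonic function $h$ in $B_{r'}$ with error at most $E=Ct^{-1}M(\rho)^{1-\beta}R^{-\beta}$. Since $|h|=2h^+-h$ and $h$ has the mean value property, $\avg_{B_{r'}}|h|\leq C(Q+E)$. Hence $|h|\leq Ct^{-n}(Q+E)$ in $B_r$. By Young's inequality,
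\[M(r)\leq Ct^{-n-1}\big(Q+M(\rho)^{1-\beta}R^{-\beta}\big)\leq\tfrac12M(\rho)+Ct^{-(n+1)/\beta}(Q+1/R).\]
Now apply Lemma \ref{lem iter}.
\end{proof}

The next result sharpens \cite[Theorem 1.4]{BTWW}, where the blowing down limit is obtained along subsequences.

\begin{prop}\label{prop poly}
Let $(u,v)$ be a positive solution of \eqref{eq} in $\R^n$ with polynomial growth. Then there is a nonzero homogeneous harmonic polynomial $\Psi$, of degree $d\geq1$, such that
\[|u-\Psi^+|+|v-\Psi^-|\leq C(1+|x|)^{d-\beta}.\]
\end{prop}

\begin{proof}
Let $d$ be the infimum of all $D$ such that $M(R)=O(R^D)$. By Theorem \ref{thm known}(i), $d\geq1$. Choose $D>d$ and a non-integer $p>0$ with $D(1-\beta)-\beta\leq p\leq d-\beta$. Theorem \ref{thm approx} gives harmonic functions $h_k$ in $B_{2^k}$, $k\geq0$, with error at most $C2^{kp}$. In particular $|h_{k+1}-h_k|\leq C2^{kp}$ in $B_{2^k}$.

Let $m$ be the integer part of $p$, and let $T_k$ be the Taylor polynomial of $h_{k+1}-h_k$ of degree $m$ at the origin. Then
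\begin{align*}
|T_k(x)|&\leq C2^{k(p-m)}(2^k+|x|)^m&&\text{in }\R^n,\\
|h_{k+1}-h_k-T_k|(x)&\leq C2^{k(p-m-1)}|x|^{m+1}&&\text{in }B_{2^{k-1}}.
\end{align*}
Since $m<p<m+1$, the functions $h_k-\sum_{i<k}T_i$ converge locally uniformly to an entire harmonic function $h$, and $|h-h_k|\leq C2^{kp}$ in $B_{2^{k-1}}$. Hence $|u-h^+|+|v-h^-|\leq C(1+|x|)^p$. So $h$ is a polynomial, and its degree equals $d$ because $p<d$. Let $\Psi$ be its leading homogeneous part.
\end{proof}

\section{One dimensional symmetry}

In this section we prove Theorem \ref{thm sym}. In each case we show that the solution has polynomial growth, and that $d=1$ in Proposition \ref{prop poly}. Theorem \ref{thm known}(ii) then finishes the proof. Constants may depend on the solution.

\begin{proof}[Proof under condition (a)]
By Corollary \ref{coro har}, $\liminf R^{-2}M(R)=0$. By Theorem \ref{thm known}(iii) the growth is polynomial. By Proposition \ref{prop poly}, $M(R)$ is comparable to $R^d$ for large $R$. Hence $d=1$.
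\end{proof}

\begin{proof}[Proof under condition (b)]
After a rotation, the given directions span $\{x_n=0\}$. Let $1\leq R\leq r<\rho\leq3R/2$, $t=(\rho-r)/R$ and $r_i=r+itR/4$. Theorem \ref{thm approx} gives a harmonic function $h$ in $B_{r_3}$ with error at most $E=Ct^{-1}M(\rho)^{1-\beta}$. Since $|h|\leq C+E$ in $B_1$, we have $|h(0)|+|\nabla h(0)|\leq C(1+E)$.

Let $e$ be one of the given directions. Convolution with a radial mollifier of radius $tR/4$ does not change $h$, and it preserves the monotonicity of $w$. Hence $\partial_eh\geq-CE/t$ in $B_{r_2}$. The Harnack inequality gives $|\partial_eh|\leq Ct^{-n}(1+E)$ in $B_{r_1}$. The same bound follows for $\partial_jh$, $j<n$. By the gradient estimate and the equation $\partial_{nn}h=-\sum_{j<n}\partial_{jj}h$,
\[|D^2h|\leq CR^{-1}t^{-n-1}(1+E)\quad\text{in }B_r .\]
Therefore
\[M(r)\leq CRt^{-n-2}\big(1+M(\rho)^{1-\beta}\big)\leq\tfrac12M(\rho)+C\big(Rt^{-n-2}\big)^{1/\beta}.\]
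By Lemma \ref{lem iter}, $M(R)\leq CR^{1/\beta}$.

The polynomial $\Psi$ of Proposition \ref{prop poly} is the limit of $R^{-d}w(Rx)$. So $\partial_e\Psi\geq0$ for each given direction, and $\partial_e\Psi$ is constant by the Liouville theorem. Since $\Delta\Psi=0$, it follows that $D^2\Psi=0$. Thus $d=1$.
\end{proof}

\begin{proof}[Proof under condition (c)]
By scaling we may take $L=1$. In $\{x_n>1\}$ we have $\Delta v\geq v^3$, so $v\leq C$ in $\{x_n\geq2\}$ by the Keller--Osserman estimate. Also $\Delta w=-uvw$, so $w$ is nonnegative and superharmonic in $\{x_n>1\}$. Hence
\[\avg_{B_\rho(y)}w\leq2^n\inf_{B_\rho(y)}w\qquad\text{whenever }B_{3\rho}(y)\subset\{x_n>1\}.\]
A point $z$ with $z_n\geq5$ can be joined to $5e_n$ by a chain of at most $C\log(2+|z|)$ such balls, in which consecutive balls have comparable radii and overlap in a fixed proportion. So the mean of $w$ on $B_1(z)$ grows at most polynomially in $|z|$. Since $u=w+v$ is subharmonic, and the lower half space can be treated in the same way, there is a $p$ such that
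\[u+v\leq C(1+|z|)^p\ \text{ in }B_{1/2}(z),\qquad\text{whenever }|z_n|\geq5 .\]

Let $R\geq1$ and $x\in B_R$. Choose $z$ with $|z_n|\geq5$ and $|z-x|\leq5$, and put $M_1=1+M(R+25)$. Theorem \ref{thm approx} gives a harmonic function $h$ in $B_{10}(z)$ with error at most $CM_1^{1-\beta}$. We have $|h|\leq CM_1$ in $B_{10}(z)$, and $|h|\leq CR^pM_1^{1-\beta}$ in $B_{1/2}(z)$. The three spheres theorem gives $|h(x)|\leq CR^pM_1^{1-\gamma}$ for some $\gamma=\gamma(n)\in(0,\beta)$. Thus $F(R)=\log(1+M(R))$ satisfies
\[F(R)\leq C+p\log R+(1-\gamma)F(R+25).\]
Iterating, we get $F(R)\leq C+C\log R+(1-\gamma)^kF(R+25k)$ for every $k$. Since $F$ is nondecreasing, the growth hypothesis makes the last term tend to zero along a subsequence. So the growth is polynomial.

The polynomial $\Psi$ now satisfies $x_n\Psi\geq0$. Hence it is not orthogonal to $x_n$ on the unit sphere, and $d=1$.
\end{proof}

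\section{A monotone solution which is not one dimensional}

In this section we prove Theorem \ref{thm mono}. It suffices to treat $n=3$. Indeed, adding variables preserves all the stated properties; for minimality this follows from Fubini's theorem. We write $x=(x',x_3)$, $P=x_1x_2+x_3$ and $\alpha=19/20$.

At scale $r$, Theorem \ref{thm approx} only gives an error $r^{2-3\beta}$, which hides the term $x_3$. We do better by using Lemma \ref{lem flat} away from the $x_3$ axis.

\begin{lem}\label{lem P}
Let $K\geq1$, $r\geq r_0(K)$ and $\tau=r^{-20}$. Let $(u,v)$ solve \eqref{eq} in an open set $\Omega\subset\{|x'|<r,\ |x_3|<2r^2\}$. Let $\zeta$ be a harmonic polynomial such that, within distance $r$ of $\Omega$,
\[|\zeta|\leq Kr^2,\qquad|D^j\zeta|\leq Kr^{1-j}\quad(1\leq j\leq4).\]
If $W_{\tau/2}\geq P+\zeta$ on $\partial\Omega$, then $w\geq P+\zeta-2r^{9/10}$ in $\Omega$. The same holds with $-P$ in place of $P$.
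\end{lem}

\begin{proof}
The sign of $P$ plays no role below. Put $a=r^{1/20}$, $\ell(x)=(a^2+|x'|^2)^{1/2}$ and $\chi=a\ell^{4/5}$. Then
\[\Delta\chi\geq\tfrac12a\ell^{-6/5},\qquad|D^j\chi|\leq Ca\ell^{4/5-j},\qquad0\leq\chi\leq2r^{17/20}\ \text{ on }\overline\Omega .\]
Let $t$ be the maximum of $P+\zeta+\chi-W_\tau$ on $\overline\Omega$, attained at $x_0$. Since $w\geq W_\tau-\tau$, it suffices to show that $t\leq r^{9/10}$. Suppose not, and put $\psi=P+\zeta+\chi-t$. Then $W_{\tau/2}\geq\psi+\frac12r^{9/10}$ on $\partial\Omega$, so $x_0\in\Omega$. By Lemma \ref{lem easy}, $v(x_0)=\tau=-\psi(x_0)$.

Let $L=\ell(x_0)\in[a,2r]$. On $B_{L/2}(x_0)$ the function $\ell$ is comparable to $L$. Apply \eqref{scal} at $x_0$ with radius $L/2$ and $m=L^2$. The new parameter is $\tilde\kappa=L^6/4$, and the new threshold $\tau/L^2$ lies in $[\tilde\kappa^{-100},\tilde\kappa^{-3}]$. After this scaling, the derivatives of $P$ of orders $1$ to $4$ are bounded by an absolute constant. Those of $\zeta$ and $\chi$ are at most $CK/a$ and $Ca^{-1/5}$ respectively, and so tend to zero as $r\to\infty$. The rescaled Laplacian of $\psi$ and the rescaled gap on the boundary are both at least $caL^{-6/5}$.

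If $|x_0'|\geq a$, then $|\nabla P(x_0)|\geq L/\sqrt2$, so the rescaled gradient of $\psi$ at $x_0$ is at least $1/4$. Moreover $caL^{-6/5}\geq\tilde\kappa^{-1/5}$, because $a$ is large. So Lemma \ref{lem flat} applies. If $|x_0'|<a$, then $L\leq\sqrt2a$, and $caL^{-6/5}\geq cL^{-1/5}\geq\tilde\kappa^{-1/20}$. So Lemma \ref{lem gen} applies. In both cases $v(x_0)<\tau$, a contradiction.
\end{proof}

Next we pass from one scale to a smaller one. We use the relaxed limits of Barles-Perthame \cite{BP}.

\begin{lem}\label{lem improve}
There are $\theta\in(0,1/8)$ and $r_1$ with the following property. If $r\geq r_1$, and $(u,v)$ solves \eqref{eq} in $B_r$ with $w(0)=0$ and $|w-P|\leq r^\alpha$, then $|w-P|\leq(\theta r)^\alpha$ in $B_{\theta r}$.
\end{lem}

\begin{proof}
Consider any sequence of such solutions with $r=r_k\to\infty$, and put
\[E_k(y)=r^{-\alpha}(w-P)(ry),\qquad|E_k|\leq1,\qquad E_k(0)=0 .\]
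We show that a subsequence converges locally uniformly in $B_{1/4}$ to a harmonic function $E$. Then $|E|\leq C\theta\leq\theta^\alpha/2$ in $B_\theta$ for a small absolute constant $\theta$, and the lemma follows by contradiction.

By Corollary \ref{coro har}, $u+v\leq Cr^2$ in $B_{r/2}$. By Lemma \ref{lem lip}, at points of $B_{r/4}$ where one component is at least $r^{2/3}$, the other is at most $Cr^2\exp(-cr^{1/3})$. This has two consequences. First, by \eqref{W2},
\begin{equation}\label{Ww}
W_{\tau/2}\geq w-r^{2/3}\quad\text{in }B_{r/4},\qquad\tau=r^{-20}.
\end{equation}
Second, $\Delta E_k\to0$ locally uniformly in $B_{1/4}\setminus\{y_1y_2=0\}$, because $|w(ry)|\geq cr^2$ on compact subsets of this set. After passing to a subsequence, $E_k$ converges locally uniformly there. Hence the functions
\[E_*(y)=\liminf_{k\to\infty,\ z\to y}E_k(z),\qquad E^*(y)=\limsup_{k\to\infty,\ z\to y}E_k(z)\]
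agree almost everywhere in $B_{1/4}$.

Let $B\Subset B_{1/4}$ be a ball, and let $q$ be a harmonic polynomial with $q<E_*$ on $\partial B$. There is $\delta>0$ such that $E_k\geq q+\delta$ on $\partial B$ for large $k$. By \eqref{Ww}, Lemma \ref{lem P} applies with $\Omega=rB$ and $\zeta(x)=r^\alpha q(x/r)$. It gives $E_k\geq q-2r^{9/10-\alpha}$ in $B$, and so $E_*\geq q$ in $B$. Since $E_*$ is lower semicontinuous and harmonic polynomials are dense in $C(\partial B)$, $E_*$ is superharmonic. Exchanging $u$ and $v$, we see that $E^*$ is subharmonic. Hence, for small $\rho$,
\[E^*(y)\leq\avg_{B_\rho(y)}E^*=\avg_{B_\rho(y)}E_*\leq E_*(y)\leq E^*(y).\]
So $E_*=E^*$ is harmonic, and the convergence is locally uniform.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm mono}]
{\bf Step 1. Monotone solutions in a cylinder.} Let $R$ be large, let $Z=\{|x'|<R\}$, and let $F$ be the truncation of $P$ at the levels $\pm3R^2$. It is bounded, Lipschitz on $\partial Z$, and nondecreasing in $x_3$. Put $v_0=3R^2$, and define $u_k,v_k$ as the bounded solutions of the linear problems
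\[\Delta u_k=v_{k-1}^2u_k,\quad\Delta v_k=u_k^2v_k\ \text{ in }Z,\qquad(u_k,v_k)=(F^+,F^-)\ \text{ on }\partial Z .\]
The maximum principle holds for bounded functions in $Z$. By induction, $0\leq u_k,v_k\leq3R^2$, the sequence $u_k$ is nondecreasing, and the sequence $v_k$ is nonincreasing. Comparison with translates shows, again by induction, that $\partial_3u_k\geq0\geq\partial_3v_k$. By H\"older estimates up to the boundary, the limit $(u,v)$ solves \eqref{eq} in $Z$ with boundary values $(F^+,F^-)$. It satisfies $\partial_3u\geq0\geq\partial_3v$.

{\bf Step 2. The largest scale.} We apply Lemma \ref{lem P} with
\[r=R,\qquad\Omega=Z\cap\{|x_3|<2R^2\},\qquad\zeta=R^{-2}(|x'|^2-2x_3^2)-1,\]
and an absolute constant $K$. On the lateral boundary $F=P$ and $\zeta\leq0$, so $W_{\tau/2}\geq P+\zeta$ there. On the top and the bottom, $P+\zeta\leq\frac52R^2-8R^2\leq-v\leq W_{\tau/2}$. The same argument works for $(v,u)$ and $-P$. Since $\zeta\geq-3$ in $B_R$, we get
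\[|w-P|\leq3R^{9/10}\quad\text{in }B_R .\]

{\bf Step 3. Passing to the limit.} By Step 2, $w(0,0,t_R)=0$ for some $|t_R|\leq3R^{9/10}$. Translate this point to the origin. The translated solution satisfies $w(0)=0$ and $|w-P|\leq6R^{9/10}\leq(R/2)^\alpha$ in $B_{R/2}$. Iterating Lemma \ref{lem improve}, we obtain
\[|w-P|\leq C(1+|x|)^\alpha\quad\text{in }B_{R/2},\]
with $C$ independent of $R$. By Corollary \ref{coro har}, these solutions are locally uniformly bounded. As $R\to\infty$, a subsequence converges to an entire solution $(u,v)$ with quadratic growth, which satisfies the same estimate and $\partial_3u\geq0\geq\partial_3v$.

Neither component vanishes identically, so both are positive. Lemma \ref{lem lip} gives $\min(u,v)\leq C(1+|x|)^{2/3}$. Since $u-w^+=v-w^-=\min(u,v)$, \eqref{asymp} follows. In particular $R^{-2}w(Rx)\to x_1x_2$, so the solution is not one dimensional.

By \eqref{asymp}, $u\to\infty$ as $x_3\to+\infty$, locally uniformly in $x'$. Since $v$ is nonincreasing in $x_3$, \eqref{exp} then gives $v\to0$. The limit $x_3\to-\infty$ is symmetric. Finally,
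\[\Delta\partial_3u=v^2\partial_3u+2uv\,\partial_3v\leq v^2\partial_3u,\]
and $\partial_3u\not\equiv0$. So $\partial_3u>0$ by the strong maximum principle, and likewise $\partial_3v<0$.

{\bf Step 4. Minimality.} The argument is the usual one for monotone solutions with limits, cf.\ \cite{AAC}. Let $(\bar u,\bar v)$ minimize the energy in a ball $B$ with boundary values $(u,v)$. Taking absolute values, we may assume that it is a solution of \eqref{eq} which is positive and continuous on $\overline B$. Put $(u^t,v^t)=(u,v)(\cdot+te_3)$. The inequalities $u^t>\bar u$ and $v^t<\bar v$ hold on $\overline B$ for large $t$, and on $\partial B$ for all $t>0$. As long as they hold weakly in $B$, we have
\[\Delta(u^t-\bar u)\leq\bar v^2(u^t-\bar u),\qquad\Delta(\bar v-v^t)\leq\bar u^2(\bar v-v^t).\]
By the strong maximum principle they persist for all $t>0$. Hence $u\geq\bar u$ and $v\leq\bar v$. Negative translations give the reverse inequalities. So $(u,v)=(\bar u,\bar v)$ in $B$.
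\end{proof}

\section{A counterexample to the Gibbons type conjecture}

In this section we prove Theorem \ref{thm gib}. It suffices to treat $n=2$. We write $\la t\ra=(1+|t|^2)^{1/2}$ and
\[w_0(x)=\operatorname{sign}(x_2)\operatorname{Re}\,(|x_2|+ix_1)^{3/4}.\]
Off the $x_1$ axis, $w_0$ is harmonic, it has the sign of $x_2$, and $c|x|^{3/4}\leq|w_0|\leq|x|^{3/4}$. We look for a solution with $w$ close to $w_0$ in a weighted $L^2$ norm. The weight will be extremely small along the axis, where $w_0$ jumps.

For a function $f$ on a ball $B$, we denote by $\delta(f;B)$ the infimum of $\sup_B|f-h|$ over all harmonic functions $h$ in $B$.

\subsection{A local estimate}

\begin{lem}\label{lem local}
Let $(u,v)$ solve \eqref{eq} in $B_{8r}(z)$, and let $D^2=\avg_{B_{8r}(z)}(w-w_0)^2$.
\begin{itemize}
\item[(i)] There is an absolute constant $K_0$ with the following property. If $B_{8r}(z)\subset\{x_2>0\}$ and $m:=w_0(z)\geq K_0(D+1/r)$, then $u\geq cm$ and $v\leq Cme^{-cmr}$ in $B_r(z)$. The same holds in $\{x_2<0\}$, with $m=-w_0(z)$ and with $u$ and $v$ exchanged.
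\item[(ii)] Assume that $B_{8r}(z)$ does not meet the $x_1$ axis, or that $|w_0|\leq K/r$ in it. Then for every $\varepsilon\in(0,1)$,
\[\delta\big(w-w_0;B_r(z)\big)\leq\varepsilon D+C(K)\,\varepsilon^{-1/\beta}r^{-1}.\]
\end{itemize}
\end{lem}

\begin{proof}
(i) By Corollary \ref{coro har}, $u+v\leq Cm$ in $B_{4r}(z)$. Theorem \ref{thm approx} gives a harmonic function $h$ in $B_{3r}(z)$ with $|w-h|\leq Cm(mr)^{-\beta}\leq CK_0^{-\beta}m$. The mean of $|h-w_0|$ on this ball is then at most $CK_0^{-\beta}m$. Since $h-w_0$ is harmonic, $|w-w_0|\leq CK_0^{-\beta}m$ in $B_{2r}(z)$. By the Harnack inequality, $w_0\geq cm$ there. So $u\geq w\geq cm$ in $B_{2r}(z)$ if $K_0$ is large, and \eqref{exp} gives the bound for $v$.

(ii) In the situation of (i), $|\Delta(w-w_0)|\leq Cm^3e^{-cmr}\leq Cr^{-3}$ in $B_r(z)$. Hence $\delta(w-w_0;B_r(z))\leq C/r$. In all other cases the mean of $|w|$ on $B_{8r}(z)$ is at most $C(D+1/r)$, and $\delta(w_0;B_r(z))\leq K/r$. By Corollary \ref{coro har} and Theorem \ref{thm approx},
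\[\delta(w;B_r(z))\leq C(D+1/r)^{1-\beta}r^{-\beta},\]
and Young's inequality finishes the proof.
\end{proof}

\subsection{A weighted estimate}

\begin{lem}\label{lem weight}
There is a subharmonic function $\Phi$ on $\R^2$ such that $0\leq\Phi\leq Ce^{2|x_1|}$, $e^{-\Phi}$ is Lipschitz continuous, and
\[\Phi=0\ \text{ for }|x_2|\geq\pi,\qquad\Delta\Phi\geq1\ \text{ and }\ e^\Phi\geq\cosh x_1\ \text{ for }|x_2|<3/2 .\]
\end{lem}

\begin{proof}
Let $G(t)=t+t^2/2$ for $t\geq0$ and $G(t)=-\log(1-t)$ for $t\leq0$. This function is convex and $C^2$. Put
\[p=\cosh x_1\cos x_2,\qquad\Phi_0=G(p)+\log\cosh x_1 .\]
Since $p$ is harmonic, $\Phi_0$ is subharmonic. Where $p\leq0$ we have $e^{-\Phi_0}=1/\cosh x_1-\cos x_2$. Where $p\geq0$ we have $|\nabla\Phi_0|\leq(1+p)\cosh x_1+1\leq2e^{\Phi_0}$. So $e^{-\Phi_0}$ is Lipschitz, and $\Phi_0<0$ on $\{|x_2|=\pi\}$. For $|x_2|<3/2$ we have $p>0$, and
\[\Delta\Phi_0=|\nabla p|^2+\cosh^{-2}x_1\geq\sinh^2x_1+\cosh^{-2}x_1\geq1 .\]
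Take $\Phi=\Phi_0^+$ for $|x_2|\leq\pi$, and $\Phi=0$ elsewhere.
\end{proof}

Let $A=1000$ and $R\geq2$. Define
\[\phi=A\Phi+\tfrac43\log\la x\ra-\tfrac12\log\la x_2\ra,\qquad\omega=e^{-\phi}\big(1-|x|^2/R^2\big)^A\ \text{ in }B_R .\]
In the rest of this section $C$ does not depend on $R$, while $C_R$ may. The functions $\log\la x\ra$ and $-\log(1-|x|^2/R^2)$ are subharmonic. The function $-\log\la x_2\ra$ has Laplacian $(x_2^2-1)\la x_2\ra^{-4}$, which is at least $-1$ everywhere and at least $c\la x_2\ra^{-2}$ for $|x_2|\geq3/2$. Hence, in the sense of distributions,
\begin{equation}\label{psh}
\Delta\log\omega^{-1}\geq c\la x_2\ra^{-2},\qquad\Delta\log\big(\omega^{-1}\la x_2\ra^{-2}\big)\geq c\la x_2\ra^{-2}.
\end{equation}

For a small absolute constant $c_0$, define a local scale in $B_R$ by
\[r(x)=c_0\min\big\{\la x_2\ra e^{-\Phi(x)},\ R-|x|\big\},\qquad\lambda(x)=\la x_2\ra/r(x)\geq1 .\]
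The function $r$ has Lipschitz constant $Cc_0$. On $B_{8r(x)}(x)$, each of $r$, $\lambda$, $\la x_2\ra$ and $\omega$ is comparable to its value at $x$. Since $\lambda\leq Ce^\Phi(1-|x|^2/R^2)^{-1}$, we have
\begin{equation}\label{integ}
\int_{B_R}\lambda^A\la x_2\ra^{-2}\omega\leq C\int_{\R^2}\la x\ra^{-4/3}\la x_2\ra^{-3/2}\leq C .
\end{equation}
Choose a Whitney type covering of $B_R$ by balls $B^j=B_{r_j}(z_j)$, $r_j=r(z_j)$. That is, the dilated balls $8B^j\subset B_R$ have bounded overlap, and there is a partition of unity $\chi_j\in C_0^\infty(B^j)$ with $|D^k\chi_j|\leq Cr_j^{-k}$ for $k\leq2$. Write $\lambda_j=\lambda(z_j)$ and $\omega_j=\omega(z_j)$.

Let $\|\cdot\|$ be the norm of $L^2(B_R,\omega\,dx)$. Let $\HH$ be the closed subspace of harmonic functions, and let $\Pi$ be the orthogonal projection onto $\HH$.

\begin{lem}\label{lem dist}
For every $f\in L^2(B_R,\omega\,dx)$,
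\[\|f-\Pi f\|^2\leq C\sum_j\delta(f;B^j)^2\,r_j^2\lambda_j^4\,\omega_j .\]
\end{lem}

\begin{proof}
We use H\"ormander's inequality \cite{H}. If $\Delta\psi\geq q$, then for complex valued $\xi\in C_0^\infty$,
\[\int q|\xi|^2e^\psi\leq4\int|\partial_{\bar z}\xi|^2e^\psi .\]
For smooth $\psi$ this follows from the identity $[T^*,T]=\Delta\psi/4$, where $T=\partial_{\bar z}-\psi_{\bar z}/2$. By mollification it extends to continuous $\psi$ and $q$. Let $\eta\in C_0^\infty(B_R)$ be real. Apply the inequality to $\xi=\partial_z\eta$ with the first weight in \eqref{psh}, and to $\xi=\eta$ with the second. This gives
\begin{equation}\label{carl}
\int Y^2\omega^{-1}\leq C\int|\Delta\eta|^2\omega^{-1},\qquad Y:=|\Delta\eta|+\la x_2\ra^{-1}|\nabla\eta|+\la x_2\ra^{-2}|\eta| .
\end{equation}
Since $\Delta(\chi_j\eta)$ annihilates harmonic functions in $B^j$,
\[\Big|\int f\Delta\eta\Big|\leq\sum_j\delta(f;B^j)\int|\Delta(\chi_j\eta)|\leq C\sum_j\delta(f;B^j)\,r_j\lambda_j^2\,\|Y\|_{L^2(B^j)} .\]
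By Weyl's lemma, the functions $\omega^{-1}\Delta\eta$ are dense in $\HH^\perp$. The lemma now follows from the Cauchy--Schwarz inequality and \eqref{carl}.
\end{proof}

\subsection{The construction}

\begin{prop}\label{prop R}
For every $R\geq2$ there are $\varrho\in(0,1)$ and a solution of \eqref{eq} in $B_{R-\varrho}$ such that $\int_{B_{R-\varrho}}(w-w_0)^2\omega\leq C$.
\end{prop}

\begin{proof}
Write $B'=B_{R-\varrho}$, where $\varrho$ will be chosen small depending on $R$. Given $g\in\HH$ and a pair $(u,v)$ on $B'$, let $e=u-v-g$ in $B'$ and $e=0$ in $B_R\setminus B'$.

{\bf Step 1.} We find $g\in\HH$ and a solution in $B'$, with boundary values $(g^+,g^-)$, such that
\begin{equation}\label{orth}
\Pi(g+e-w_0)=0 .
\end{equation}

Let $K$ be large, and let $K'$ be the supremum of $|g|$ on $\partial B'$ over all $g\in\HH$ with $\|g\|\leq K$. Consider the closed convex set of triples $(a,b,g)$ with $a,b\in C(\overline{B'};[0,K'])$, $g\in\HH$ and $\|g\|\leq K$. For such a triple, solve the linear problems
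\[\Delta u=b^2u,\quad\Delta v=a^2v\ \text{ in }B',\qquad(u,v)=(g^+,g^-)\ \text{ on }\partial B' .\]
Map $(a,b,g)$ to $(u,v,\tilde g)$, where $\tilde g$ is the radial retraction of $\Pi(w_0-e)$ onto the ball of radius $K$. This is a continuous map of the set into itself. It is compact, because $u$, $v$ and $g|_{\overline{B'}}$ are bounded in $C^{1/2}(\overline{B'})$. By Schauder's theorem it has a fixed point.

At the fixed point, $(u,v)$ solves \eqref{eq}. Corollary \ref{coro dir} gives
\begin{equation}\label{ebound}
\sup|e|\leq C_R\,\varrho^{-1}\Big(\sup_{B_{R-\varrho/2}}|g|\Big)^{1-\beta}.
\end{equation}
So $\|\Pi(w_0-e)\|\leq C(R,\varrho)(1+K^{1-\beta})<K$ if $K$ is large. Hence the retraction is inactive, and \eqref{orth} holds.

{\bf Step 2.} Put $f=g+e-w_0$, which equals $w-w_0$ in $B'$, and let $N=\|f\|<\infty$. By \eqref{orth} and Lemma \ref{lem dist},
\begin{equation}\label{sum}
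N^2\leq C\sum_j\delta(f;B^j)^2\,r_j^2\lambda_j^4\,\omega_j .
\end{equation}

First consider the balls with $8B^j\subset B'$. If $8B^j$ meets the $x_1$ axis, then $z_j$ is within distance $1$ of this axis, and $r_j\leq C/\cosh x_1$ on $8B^j$. So $|w_0|\leq C/r_j$ on $8B^j$. Hence Lemma \ref{lem local}(ii) applies to all these balls. We use it with $\varepsilon=\varepsilon_0\lambda_j^{-2}$. Since $r^{-2}=\lambda^2\la x_2\ra^{-2}$ and $6+4/\beta\leq A$, their contribution to \eqref{sum} is at most
\[C\varepsilon_0^2N^2+C\varepsilon_0^{-2/\beta}\int_{B_R}\lambda^{6+4/\beta}\la x_2\ra^{-2}\omega\leq\tfrac14N^2+C .\]
Here we fixed a small absolute constant $\varepsilon_0$ and used \eqref{integ}.

The remaining balls lie in the annulus $\{R-3\varrho<|x|<R\}$. There $\lambda^4\omega\leq C_R\varrho^{A-4}$ and $\delta(f;B^j)\leq\sup|e|+C_R$. So their contribution is at most $C_R\varrho^{A-3}(1+\sup|e|)^2$.

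In the annulus $\{R-3\varrho/4<|x|<R-\varrho/4\}$ we have $g=f+w_0$ and $\omega\geq\varrho^A/C_R$. The mean value property and the maximum principle give
\[\sup_{B_{R-\varrho/2}}|g|\leq C_R\,\varrho^{-1-A/2}(N+1).\]
By \eqref{ebound}, the contribution of the remaining balls is therefore at most
\[C_R\,\varrho^{A-5-(A+2)(1-\beta)}(N+1)^2\leq C_R\,\varrho^3(N+1)^2 .\]
If $\varrho$ is small, \eqref{sum} becomes $N^2\leq\frac12N^2+C$. Hence $N\leq C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm gib}]
Let $R\to\infty$ in Proposition \ref{prop R}. The functions $w$ are locally bounded in $L^2$. By Corollary \ref{coro har}, the solutions are locally uniformly bounded. A subsequence converges to a nonnegative entire solution of \eqref{eq}, and Fatou's lemma gives
\begin{equation}\label{final}
\int_{\R^2}(w-w_0)^2e^{-\phi}\leq C .
\end{equation}
Since $\phi\leq Ce^{2|x_1|}+C\log\la x\ra$, Corollary \ref{coro har} on unit balls gives the doubly exponential bound.

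Let $z=(z_1,z_2)$ with $z_2$ large, and let $r=z_2/16$. On $B_{8r}(z)$ we have $\Phi=0$, so $e^\phi\leq C|z|^{4/3}$. By \eqref{final}, the quantity $D$ of Lemma \ref{lem local} is at most $C|z|^{2/3}$, while $m=w_0(z)$ is comparable to $|z|^{3/4}$. So Lemma \ref{lem local}(i) applies as soon as $z_2$ exceeds a constant independent of $z_1$. It gives
\[u(z)\geq c|z|^{3/4},\qquad v(z)\leq C|z|^{3/4}\exp\big(-c|z|^{3/4}\big).\]
The same holds for large $-z_2$, with $u$ and $v$ exchanged. Hence both components are positive, and \eqref{limits} holds uniformly in $x_1$.

Finally, $u$ is unbounded on every line. For high horizontal lines and for all lines which are not horizontal this is the estimate just proved. If $u$ were one dimensional, it would be constant on all lines of some direction, and these include a line of one of those two kinds; so it suffices to know the unboundedness there. Hence the solution is not one dimensional.
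\end{proof}

\end{document}
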